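\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\overline{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\El}{\mathsf{E}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Aut}{\mathrm{Aut}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Finiteness of special cycles]{Finiteness of special cycles on the moduli space of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

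\begin{abstract}
We prove that the Hurwitz cycles of all degrees, ramification profiles and target genera span a finite-dimensional subspace of the Chow ring of $\M_{g,n}$. The essential case is that of covers of a varying elliptic curve, which compactify special cycles of higher codimension. For these we bound the degrees of a set of generators linearly in $g$ and $n$. The rational equivalences come from a tautological relation on an auxiliary double cover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex curve of genus $g\geq 2$ and let $E$ be an elliptic curve. The lattice $H^1(C,\Z)\otimes H^1(E,\Z)$ is even and unimodular of signature $(2g,2g)$. It carries a Hodge structure of weight two with $h^{2,0}=g$, whose Hodge classes correspond to maps $C\to E$ up to translation.

The curves which admit a map of degree $d$ to some elliptic curve therefore form a special cycle $Z^o(g,d)\subset M_g$ in the sense of Kudla and Millson \cite{KM}. It has codimension $g-1$. We give it the multiplicities coming from the stack of simply branched covers with ordered branch points, and we write $Z(g,d)$ for its closure in $\M_g$. Lian \cite{Li1} conjectured that
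\begin{equation}\label{series}
\sum_{d\geq 1}[Z(g,d)]\,q^d\in \CH^{g-1}(\M_g)[[q]]
\end{equation}
is a quasimodular form, and proved it for $g=2,3$. All Chow groups in this paper have rational coefficients.

For special divisors on orthogonal Shimura varieties, the rational equivalences behind modularity are given by Borcherds products \cite{Bor}. The effect of passing to closures in a toroidal compactification was determined by Bruinier--Zemel \cite{BZ} and by Engel--Greer--Tayou \cite{EGT}. The latter ask what happens in higher codimension, and in settings which have no Borcherds products. The series \eqref{series} presents both difficulties.

A new problem appears in this setting. Modularity implies that infinitely many special cycles span a finite-dimensional vector space. This is automatic in cohomology. It is not automatic in the Chow ring, which is infinite-dimensional already for $\M_{1,11}$. Nor can one appeal to the tautological ring: $Z(g,2)$ is not tautological for $g\geq 12$ \cite{vZ}.

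We prove this finiteness, boundary included, for covers of every kind. A \emph{Hurwitz cycle} on $\M_{g,n}$ is the push-forward of the fundamental class of a stack of admissible covers with given degree, target genus and ramification profiles, under the map which remembers the source and $n$ of its labelled points. All components of the stack are taken together. Allowing disconnected sources, we get Hurwitz cycles on products of moduli spaces. See Section \ref{s:types}.

\begin{theorem}\label{main}
Let $X=\prod_i\M_{g_i,n_i}$. The Hurwitz cycles of all degrees, all target genera and all ramification profiles span a finite-dimensional subspace of $\CH^*(X)$. In particular, the coefficients of \eqref{series} span a finite-dimensional space for every $g$.
\end{theorem}

The target can be added to the source as a component of degree one. So the theorem also applies to Hurwitz correspondences in $\M_{g,n}\times\M_{h,m}$.

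Targets of genus $0$ give tautological classes by Faber--Pandharipande \cite{FP}, and for targets of genus at least $2$ the degree is bounded. In genus $1$ we prove a more precise statement, analogous to Sturm's bound for modular forms. For a stable graph $\Gamma$, let $\xi_\Gamma\colon\prod_v\M_{g_v,n_v}\to X$ be the gluing map.

\begin{theorem}\label{precise}
Every Hurwitz cycle on $X$ with target of genus one is a rational linear combination of classes
\[\xi_{\Gamma*}(H\times\alpha)\]
of the following form. The class $H$ is a Hurwitz cycle with target of genus one on the factors indexed by a possibly empty set $V$ of vertices of $\Gamma$. The class $\alpha$ is tautological on the other factors. For every $v\in V$, the degree $d_v$ of the corresponding component of the cover satisfies
\[4d_v\leq 3g_v-3+n_v.\]
\end{theorem}

Kudla's boundary problem \cite{Kud}, in the form of \cite[Conjecture 2.2]{GT}, asks that the closures of special cycles be corrected using a fixed finite set of boundary cycles. For the cycles $Z(g,d)$ we obtain the following.

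\begin{corollary}\label{cor}
For each $g\geq2$ there are finitely many cycles $\Delta_1,\dots,\Delta_r$ supported on the boundary of $\M_g$, and rational numbers $a_i(d)$, such that the classes
\[[Z(g,d)]+\sum_{i=1}^r a_i(d)[\Delta_i]\in\CH^{g-1}(\M_g),\qquad d\geq1,\]
satisfy exactly the same linear relations as the classes $[Z^o(g,d)]$ in $\CH^{g-1}(M_g)$.
\end{corollary}

These results fall short of Lian's conjecture. We construct a rational equivalence in every large degree, but we do not identify these equivalences with the relations among coefficients of quasimodular forms. The method also uses the curve $C$ itself, so it says nothing about the conjecture of Greer and Lian \cite{GL} on $\mathcal A_g$ away from the Torelli locus.

\subsection{Strategy of the proof}
Write $E$ as a double cover of $\P^1$. A cover $C\to E$ of degree $d$ gives a cover $C\to\P^1$ of degree $2d$, and such composites have codimension $4d$ among all covers of the four-pointed line. They can be recognized from the curve $\widetilde C=C\times_{\P^1}E$. This curve is generically smooth. For a composite, it is the union of two copies of $C$ meeting at $4d$ points.

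When $d$ is large, localization on stable maps to $\P^1$ gives a tautological relation of codimension $4d$ in which this two-component stratum occurs. We pull the relation back along the family $\widetilde C$ and push it forward along the family $C$. Terms which do not depend on whether a component of $C$ lifts to $E$ are tautological by \cite{FP}. One term is a non-zero multiple of the cycle we started with. The others involve covers of $E$ of smaller degree or smaller genus. An induction on the ramification then treats all profiles.

\subsection{Comparison with earlier work}
Garc\'ia, Greer and Iribar L\'opez \cite{GGI} proved that the classes $[Z^o(g,d)]$ form a cusp form of weight $2g$ in the cohomology of the open space $M_g$. They deduce this from cohomological modularity on $\mathcal A_g$, which was also obtained by Yao \cite{Yao} and announced by Cheek, Tamura and Xia. Those arguments use theta forms and do not produce rational equivalences. Oberdieck and Pixton \cite{OP} proved quasimodularity in the cohomology of $\M_{g,n}$ for a fixed elliptic target. On orthogonal Shimura varieties, modularity in Chow groups of higher codimension \cite{BW} is built from the case of special divisors, and we have no such divisors here.

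We borrow several ideas. Tautological relations from the equivariant theory of $\P^1$ are well known, see Janda \cite{Jan}. The intersection formula of Section \ref{s:formula} is a version of results of Schmitt--van Zelm \cite{SvZ} and Lian \cite{Li2}. Ionel \cite{Ion} and Faber--Pandharipande transport relations from the target of a cover to its source, whereas we start from a double cover of the source. That localization on an auxiliary space can determine curve counts of large degree from those of small degree is familiar from work on Calabi--Yau hypersurfaces \cite{CLLL,CJR,FL}, and this suggested our construction.

\subsection{Organization of the paper}
Section 2 constructs the tautological relation. Section 3 describes the boundary of Hurwitz stacks and introduces the filtration used in the induction. In Section 4 we show that a cycle of large degree lies in a lower step of that filtration. The results stated above are deduced in Section 5.

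\section{Tautological relations}

\subsection{Tautological classes}
For a product $X$ of moduli stacks of stable curves, let $R^*(X)\subset\CH^*(X)$ be the subring generated by the tautological rings of the factors. A stable graph for $X$ is a tuple of stable graphs, one for each factor. If $\alpha$ is an $\Aut(\Gamma)$-invariant polynomial in the $\kappa$ and $\psi$ classes of $\M_\Gamma=\prod_v\M_{g_v,n_v}$, we set
\[[\Gamma,\alpha]=\frac{1}{|\Aut(\Gamma)|}\,\xi_{\Gamma*}\alpha,\qquad[\Gamma]=[\Gamma,1].\]
The $\kappa$ classes are defined with the log dualizing sheaf. We use the following standard facts.
\begin{enumerate}
\item[(T1)] The decorated strata $[\Gamma,\alpha]$ span $R^*(X)$, which is therefore finite-dimensional. Tautological classes are preserved by pull-back and push-forward along gluing maps, forgetful maps and projections \cite[Appendix A]{GP2}.
\item[(T2)] For $h\leq1$, the undecorated strata span $R^*(\M_{h,m})$, because the $\psi$ classes are combinations of boundary divisors.
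\item[(T3)] The ring $\CH^*(\M_{0,m})$ is tautological, its intersection pairing is perfect, and $\CH^*(X\times\M_{0,m})=\CH^*(X)\otimes\CH^*(\M_{0,m})$ \cite{Kee}.
\end{enumerate}

\subsection{Bananas and roses}
Fix $g,n,k\geq1$ and put $\tilde g=2g-1+k$. Label the markings of $\M_{\tilde g,2n}$ by $p_1^\pm,\dots,p_n^\pm$.

A \emph{banana} is a stable graph with two vertices of genus $g$ joined by $k$ edges. Let $B$ be the banana with all the $p_i^+$ on one vertex and all the $p_i^-$ on the other. The \emph{rose} $O$ has one vertex of genus $2g-1$ and $k$ loops.

In a formal combination of decorated strata of codimension $k$, every graph has at most $k$ edges, and those with exactly $k$ edges are undecorated. For such a graph $\Gamma$, write $c(\Gamma)$ for the coefficient of $[\Gamma]$.

\begin{proposition}\label{relation}
Suppose that $k>g-1+n$. There is a formal combination $\cR$ of decorated strata of codimension $k$ which vanishes in $\CH^k(\M_{\tilde g,2n})$ and satisfies
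\[c(B)-c(O)=1,\qquad c(B')-c(O)=0\ \text{ for every banana }B'\neq B.\]
\end{proposition}

\begin{proof}
Let $\C^*$ act on $\P^1$ with tangent weights $\hbar$ at $0$ and $-\hbar$ at $\infty$. Push the equivariant class
\[\prod_{i=1}^n\mathrm{ev}_{p_i^+}^*[0]\cdot\mathrm{ev}_{p_i^-}^*[\infty]\cap[\M_{\tilde g,2n}(\P^1,k)]^{\rm vir}\]
forward to $\M_{\tilde g,2n}$. The result lies in $\CH^*(\M_{\tilde g,2n})[\hbar]$ and is homogeneous of degree $\tilde g-1-2k+2n$. Its component in $\CH^k$ is the coefficient of $\hbar^{2(g-1+n-k)}$. The exponent is negative, so this component vanishes.

We compute it by virtual localization \cite{GP1}. A fixed locus contributes a class $\xi_{\Gamma*}\alpha$, where $\Gamma$ is the dual graph of the generic stabilized domain and $\alpha$ is a polynomial in the $\kappa$, $\psi$ and Hodge classes of the vertices. Each edge of $\Gamma$ comes from a chain containing a non-contracted component. Hence $\Gamma$ has $e\leq k$ edges.

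Suppose that $e=k$. Then every edge is a single component of degree one, and there are no other non-contracted components. Adjacent vertices lie over different fixed points, so $\Gamma$ is not the rose. If $\Gamma$ is a banana, the insertions vanish unless $\Gamma=B$ and the vertex carrying the $p_i^+$ lies over $0$. In codimension $k$, that fixed locus contributes
\[\hbar^{g-1}(-\hbar)^{g-1}(-\hbar^2)^{-k}(-\hbar^2)^n\,[B].\]

Suppose that $e<k$, and expand the Hodge classes by Mumford's formula \cite{Mum}. An undecorated graph arises only from a monomial in the first Chern characters of the Hodge bundles, through their boundary parts $\delta/12$, where $\delta$ is the total boundary divisor. Contracting any $k-e$ edges of a banana, or of the rose, gives the one-vertex graph with $e$ loops. So we need only consider this $\Gamma$, with $\alpha=\delta^{k-e}$. The class $\delta^{k-e}$ contains every undecorated stratum with $k-e$ edges with coefficient $(k-e)!$. Thus $\xi_{\Gamma*}\alpha/|\Aut(\Gamma)|$ gives the same coefficient $\binom ke(k-e)!$ to every banana and to the rose.

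The proposition follows, after a change of sign if necessary.
\end{proof}

\begin{remark}\label{legs}
We will pull $\cR$ back to a space with more markings. The pull-back of $[\Gamma,\alpha]$ is a combination of decorated strata whose graphs stabilize to $\Gamma$. A banana or a rose with additional legs therefore has the same coefficient as the graph obtained by deleting those legs.
\end{remark}

\section{Hurwitz stacks}

\subsection{Types and correspondences}\label{s:types}
A \emph{type} $\tau$ prescribes:
\begin{enumerate}
\item the genus $h$ of a target curve and a set $J$ of marked points on it;
\item an ordered set of source components, with genera $g_v$, degrees $d_v\geq1$ and sets $I_v$ of labelled points;
\item for each labelled point $i$, its image in $J$ and its ramification index $e_i$.
\end{enumerate}
Every ramification point must be labelled, and all pointed curves are assumed stable. The stack $H_\tau$ of covers of smooth curves of type $\tau$ is proper and \'etale over $M_{h,J}$. The closure of its image, counted with degree, is the \emph{Hurwitz correspondence}
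\[[\tau]\in\CH^*(X_\tau\times\M_{h,J}),\qquad X_\tau=\prod_v\M_{g_v,I_v}.\]
Its support is finite over $\M_{h,J}$, by the theory of admissible covers \cite{HM}. A \emph{Hurwitz cycle} is obtained by pushing $[\tau]$ forward to $X_\tau$ and forgetting some of the labelled points.

The following properties can be checked at the generic point of $\M_{h,J}$.
\begin{enumerate}
\item[(H1)] Labelling the remaining points above $J$ and then forgetting them multiplies $[\tau]$ by a positive integer.
\item[(H2)] The pull-back of $[\tau]$ under a forgetful map of the target is the correspondence of the same covers with more target points. The product of two correspondences with the same target is the correspondence of the disjoint union.
\item[(H3)] Let $h\geq1$. If a point of $J$ is neither a branch point nor the image of a retained point, then the Hurwitz cycle is zero.
\end{enumerate}
By (H1) and (H3), a given $X$ carries, up to scalars, only finitely many Hurwitz cycles with $h\geq1$ and bounded degrees.

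\subsection{The boundary}
Let $G$ be a finite group. Let $\cH$ be a stack of balanced twisted $G$-covers of stable $J$-pointed curves of genus $h$ \cite{ACV}, with prescribed local monodromy and a choice of labels. It is smooth and proper, and the target map $t\colon\cH\to\M_{h,J}$ is flat and quasi-finite. A finite $G$-set determines a family of admissible covers $C\to D$ over $\cH$. We label all components of the generic source and all points above $J$. Then $C$ is stable, and we have a source map $s$. Taking for $G$ a product of symmetric groups compactifies a fully labelled $H_\tau$ to a stack $\overline H_\tau$.

Near a point of $\cH$, each node $y$ of $D$ determines a coordinate $z_y$ and an integer $r_y$. Up to units, the smoothing parameter of $y$ is $z_y^{r_y}$, and that of a node $\nu$ of index $e_\nu$ above $y$ is $z_y^{r_y/e_\nu}$.

For a stable graph $T$ of the target, let $\cH_T=\cH\times_{\M_{h,J}}\M_T$. A generic point of $\cH_T$ has a \emph{combinatorial type} $\Theta$: the dual graph of $C$, its map to $T$, and all genera, degrees and indices. This gives a type $\Theta_u$ above each vertex $u$ of $T$. Put $H_\Theta=\prod_uH_{\Theta_u}$.

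Since $t$ is flat, the multiplicity of $\cH_T$ above a point of $H_\Theta$ counts the covers of a nearby smooth curve which degenerate to it. These correspond to the ways of gluing the given covers along the vanishing circles, and the count depends only on $\Theta$. For $\cH=\overline H_\tau$ we get
\begin{equation}\label{gluing}
(s,t)_*[\cH_T]=\sum_\Theta m_\Theta\,\xi_{\Theta*}\prod_u[\Theta_u],\qquad m_\Theta\in\Q_{>0},
\end{equation}
where $\xi_\Theta$ glues the source and the target.

Faber and Pandharipande prove that every Hurwitz cycle with target of genus $0$ is tautological, for connected or disconnected sources \cite[Proposition 1, Theorem 2]{FP}. We need the same statement for correspondences.

\begin{lemma}\label{rational}
If $h=0$, then $[\tau]\in R^*(X_\tau\times\M_{0,J})$.
\end{lemma}

\begin{proof}
By (H1), assume that $\tau$ is fully labelled. By (T3), the K\"unneth coefficients of $[\tau]$ are combinations of the classes $s_*t^*[T]$. By \eqref{gluing}, these are glued from Hurwitz cycles with targets of genus $0$.
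\end{proof}

\subsection{Intersection formula}\label{s:formula}
Let $C\to D$ be the cover at a generic point of $\cH_T$, and let $N$ be a set of nodes of $C$. Write $N_y$ for the nodes in $N$ above $y$. Let $\Gamma_N$ be the dual graph of $C$ with all edges outside $N$ contracted. For a decoration $\alpha$ of $\Gamma_N$, define $\alpha_N\in R^*(\M_T)$ by two substitutions:
\begin{itemize}
\item the $\psi$ class at a point of index $e$ becomes $1/e$ times the $\psi$ class at its image;
\item the class $\kappa_a$ of a vertex of $\Gamma_N$ becomes $\sum_u b_u\kappa_{a,u}$, where $b_u$ is the degree of the corresponding subcurve of $C$ over the component $D_u$.
\end{itemize}

\begin{proposition}\label{formula}
The class $s^*[\Gamma,\alpha]$ is the push-forward to $\cH$ of
\[\sum_T\frac1{|\Aut(T)|}\sum_N\frac{\alpha_N}{\prod_{\nu\in N}e_\nu}\prod_{y}(-\psi_y-\psi'_y)^{|N_y|-1}\cap[\cH_T].\]
Here $y$ runs over the edges of $T$. The inner sum is formed on each component of $\cH_T$, over the sets $N$ with $\Gamma_N\simeq\Gamma$ and $N_y\neq\emptyset$ for all $y$. The identity holds in the Chow group of the preimage of the stratum of $\Gamma$.
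\end{proposition}

\begin{proof}
A local branch of the stratum corresponds to a set $N$ with $\Gamma_N\simeq\Gamma$. It is cut out by the smoothing parameters of the nodes in $N$. For $\nu\in N_y$, the divisor of this parameter on $\cH$ is $1/e_\nu$ times the pull-back of the boundary divisor of $y$. The first node above $y$ cuts out that boundary divisor, and each further node contributes its normal class $-\psi_y-\psi'_y$.

The log dualizing sheaf of each component of $C$ is pulled back from $D$. The cotangent line at the image of a point of index $e$ pulls back to the $e$-th power of the cotangent line at that point. So $\alpha$ pulls back to $\alpha_N$.
\end{proof}

\subsection{The weight filtration}
The \emph{weight} of a type with $h=1$, and of its Hurwitz cycles, is $\sum_vg_vd_v$.

\begin{definition}
Let $\El_w(X)\subset\CH^*(X)$ be the span of the classes $\xi_{\Gamma*}(H\times\alpha)$, where $H$ is a Hurwitz cycle with $h=1$ and weight at most $w$ on some of the vertices of $\Gamma$, and $\alpha$ is tautological on the others. We allow the empty set of vertices, so $\El_0(X)=R^*(X)$.
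\end{definition}

These spaces are preserved by push-forward along gluing and forgetful maps, and by exterior product with tautological classes.

Suppose that a cover degenerates and that its target has a component of genus one. The components above it which come from the $v$-th source component have total degree $d_v$ and total genus at most $g_v$. So the weight does not increase. It stays the same only if, for each $v$, there is a single such component and it has genus $g_v$.

\begin{lemma}\label{normal}
Let $\tau_1,\dots,\tau_r$ be types with $h=1$ and total weight at most $w$, whose target points form subsets of $J$. Let $X=X'\times\prod_jX_{\tau_j}$, where $X'$ is a product of moduli stacks, and let $\alpha\in R^*(X\times\M_{1,J})$. Then the push-forward of $\alpha\cdot\prod_j[\tau_j]$ to $X$ lies in $\El_w(X)$.
\end{lemma}

\begin{proof}
The case $r=0$ is (T1). Otherwise, by (H1) and (H2), we reduce to a single fully labelled type $\tau$, and we may discard $X'$. We must then treat $s_*(s^*[\Gamma,\alpha_1]\cdot t^*\alpha_2)$ with $\alpha_2$ tautological.

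The coefficients in Proposition \ref{formula} depend only on the combinatorial type. So this class is a combination of push-forwards of classes $\beta\cdot\prod_u[\Theta_u]$ with $\beta\in R^*(\M_T)$. By (T2) and \eqref{gluing}, we may refine $T$ and assume $\beta=1$. Each vertex $u$ of genus $0$ then gives a tautological class. There is at most one vertex of genus $1$, and it gives a Hurwitz cycle of weight at most $w$.
\end{proof}

\section{Lowering the weight}

A \emph{marked type} is a type $\tau$ with $h=1$ together with a set $I$ of labelled points, called \emph{markings}, subject to the following conditions. Let $J_0\subset J$ be the image of $I$, and call the other points of $J$ \emph{free}.
\begin{enumerate}
\item Every source component carries a marking.
\item The unmarked points above $J_0$ are unramified.
\item Above each free point there is exactly one ramification point, and it has index $2$.
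\end{enumerate}
Retaining only the markings gives a map
\[\rho\colon\overline H_\tau\to X\times Y,\qquad X=\prod_v\M_{g_v,I\cap I_v},\qquad Y=\prod_{K\subset J_0,\ 1\leq|K|\leq2}\M_{1,K}.\]
We use $Y$ instead of $\M_{1,J_0}$ because it forgets the moduli of rational trees in the target.

Let $w$ be the weight of $\tau$. Call a class on $X\times Y$ \emph{negligible} if its product with every tautological class pushes forward into $\El_{w-1}(X)$. The goal of this section is the following theorem.

\begin{theorem}\label{lower}
Suppose that some component of the marked type $\tau$ has genus $g$, degree $d$ and $n$ markings, with $4d>g-1+n$. Then $\rho_*[\overline H_\tau]$ is negligible.
\end{theorem}

Define the \emph{defect} of $\tau$ as $\sum_{i\in I}(e_i-1)+|I|-|J_0|$. We argue by induction on $|I|$ and, for fixed $|I|$, on the defect.

\subsection{Case of defect zero}
Here the markings are unramified and lie in distinct fibers. Let $y_1,\dots,y_n$ be the images of the markings on the distinguished component. Let $\tau^\flat$ be the type formed by the other components. Its set of target points $J^\flat$ consists of their branch points and the images of their markings. Thus $|J|=2g-2+n+|J^\flat|$. If there are no other components, we set $[\tau^\flat]=1$.

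Let $\tau^+$ be $\tau$ with one more unramified target point $x_1$. Define $Y^+$ and $\rho^+\colon\overline H_{\tau^+}\to X\times Y^+$ using $J_0\cup\{x_1\}$. It suffices to show that $\rho^+_*[\overline H_{\tau^+}]$ is negligible. Indeed, the divisor $\{x_1=y_1\}$ is pulled back from $Y^+$, and it has positive degree on the generic fiber of the map which forgets $x_1$.

\medskip\noindent\textbf{Step 1: the auxiliary family.}
Let
\[J'=\{x_1,\dots,x_4\}\sqcup\{y_1,\dots,y_n\}\sqcup J^\flat\sqcup F,\qquad|F|=2g-2+4d.\]
Let $\cH\to\M_{0,J'}$ be the stack, with group $S_{2d}\times\Z/2$, of pairs of covers
\[\varphi\colon C\to P,\qquad\pi\colon E\to P.\]
Here $\varphi$ is connected of degree $2d$ and simply branched exactly over $F$, so $C$ has genus $g$. The cover $\pi$ has degree $2$ and is branched over $x_1,\dots,x_4$. All points above $J'$ are labelled. Write $x_a$ and $y^\pm$ for the labelled points of $E$, and $J_E$ for the set of them. Let $p_i\in C$ be the first labelled point above $y_i$.

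The product of the two permutation actions defines a third admissible cover $\widetilde C\to P$. Above each component of $P$ it is the normalized fiber product of $C$ and $E$. When $P$ is smooth, $\widetilde C$ is a double cover of $C$ branched at $8d$ points, so its genus is $2g-1+4d$. It carries the points $p_i^\pm=(p_i,y_i^\pm)$.

Proposition \ref{relation} applies with $k=4d$. Using Remark \ref{legs} and the source map $\tilde s$ of $\widetilde C$, we obtain
\begin{equation}\label{zero}
\tilde s^*\cR=0.
\end{equation}
This is a relation among cycles of dimension $|J'|-3-4d=|J|+1$.

Define $\Phi\colon\CH_*(\cH)\to\CH_*(X\times Y^+)$ as follows. Push forward to $\M_{g,n}\times\M_{1,J_E}$ using $C$ and $E$. Multiply by $[\tau^\flat]$, identifying each $y\in J^\flat$ with $y^+$. Then push forward to $X\times Y^+$, using the points $x_1$ and $y^+$ for $y\in J_0$. The map $\Phi$ preserves dimension, because $\overline H_{\tau^\flat}$ is flat and quasi-finite over its target. We now compute $\Phi(\tilde s^*\cR)$.

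\medskip\noindent\textbf{Step 2: lifting patterns.}
Let $\Theta$ be a combinatorial type of the pair $(\varphi,\pi)$, with target graph $T$. Let $H_\Theta$ parameterize the corresponding covers of the components $P_u$.

Consider a component $C_v$ above $P_u$. If $E_u=\pi^{-1}(P_u)$ is disconnected, then the preimage of $C_v$ in $\widetilde C$ is determined by $\Theta$. If $E_u$ is connected, there are two possibilities. The preimage of $C_v$ may be connected. Otherwise $C_v\to P_u$ lifts to $E_u$, and a lift induces a map $\sigma$ from the special points of $C_v$ to those of $E_u$. This map is well defined up to the involution of $E_u$. We call the datum ``connected'' or $\sigma$ the \emph{pattern} of $C_v$.

Apply Proposition \ref{formula} to $\widetilde C$. It expresses $\Phi(\tilde s^*\cR)$ as a sum over $\Theta$, in which the closure of $H_\Theta$ is weighted by a locally constant function
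\[\Lambda_\Theta\colon H_\Theta\to R^*(\M_T).\]
The value of $\Lambda_\Theta$ is a sum over the gluings along vanishing circles and over sets $N$ of at most $4d$ nodes of $\widetilde C$. The boundary circles of the pieces of $\widetilde C$ are determined by $\Theta$. Their distribution among components is determined by the patterns, up to deck transformations of the boundary circles of $C$, and these only permute the gluings. Hence $\Lambda_\Theta$ is a function of the patterns alone.

\medskip\noindent\textbf{Step 3: terms of smaller weight.}
Any function of the patterns is a linear combination of products $\prod_{v\in V}\mathbf 1_{\sigma_v}$, where $\mathbf 1_{\sigma_v}$ indicates that $C_v$ lifts with pattern $\sigma_v$. Weighting $H_\Theta$ by such a product gives a multiple of a product of Hurwitz correspondences, namely those of
\[E_u\to P_u,\qquad C_v\to P_u\ \ (v\notin V),\qquad C_v\to E_u\ \ (v\in V).\]
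Indeed, the intersection of their supports is finite over $\M_T$, so the product can be computed at the generic point.

By Lemma \ref{rational}, every factor is tautological except those whose target is a component $E_0\subset E$ of genus one. There is at most one such component. Its moduli point is obtained from that of $E$ by keeping one labelled point on each tree attached to $E_0$, so these factors are pulled back from $\M_{1,J_E}$. By the projection formula and Lemma \ref{normal}, the term is negligible whenever the covers $C_v\to E_0$, $v\in V$, have total weight less than $gd$.

These covers have total degree at most $d$ and total genus at most $g$. So the contribution of $\Theta$ is negligible unless $E_0$ exists and the preimage of $P_0=\pi(E_0)$ in $C$ is a single component $C_0$ of genus $g$. Call such a $\Theta$ \emph{critical}. In that case $C$ is the union of $C_0$ and rational trees, each attached at one point.

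\medskip\noindent\textbf{Step 4: critical terms.}
For $\Theta$ critical, write $\Lambda_\Theta=\Lambda'+\Lambda''$, where $\Lambda'$ is given by the same combinatorial sum with the pattern of $C_0$ replaced by ``connected''. As $\Lambda'$ does not depend on the pattern of $C_0$, its contribution is negligible by Step 3.

The function $\Lambda''$ vanishes unless there is a lift $f\colon C_0\to E_0$. In that case $\widetilde C$ contains two copies $C_0^\pm$ of $C_0$, and passing from $\Lambda_\Theta$ to $\Lambda'$ merges their vertices into one vertex of genus $2g-1$. If $C_0^+$ and $C_0^-$ remain connected after cutting the nodes in $N$, this changes neither $\Gamma_N$ nor $\alpha_N$. Thus only the sets $N$ which separate $C_0^+$ from $C_0^-$ contribute to $\Lambda''$.

Let $W$ be a component of $H_\Theta$ on which $C_0$ lifts. We bound the dimension of the locus which it sweeps out in $X\times Y^+$. A point of this locus is determined, up to finitely many choices, by:
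\begin{itemize}
\item the stabilization of $(E,x_1,(y^+)_{y\in J^\flat})$, which has at most $|J^\flat|+1$ moduli;
\item the branch points of $f$ on $E_0$, which have at most $2g-2$ moduli;
\item the stabilization of $(C,p_1,\dots,p_n)$, which has at most $n$ moduli once $C_0$ is given.
\end{itemize}
Here we use that $y_i^+$ retracts to the point $\pm f(\bar p_i)$ of $E_0$, where $\bar p_i\in C_0$ is the retraction of $p_i$ and the origin of $E_0$ is the retraction of $x_1$. We also use that $Y^+$ sees only these retractions.

The total is at most $|J|+1$, which is the dimension of our cycle. So $W$ contributes zero unless all these parameters vary independently. Assume that they do.

Then $f$ is generically unramified over the four ramification points of $E_0\to P_0$. The curve $C_0$ has $4d$ points above them, and $\varphi$ has index $2$ at each. Since $\varphi$ is unramified over the $x_a$, these $4d$ points are nodes. The tree attached at each of them contains a point above some $x_a$, and $\widetilde C\to C$ is branched there. Its preimage in $\widetilde C$ is therefore connected. We obtain $4d$ disjoint subcurves joining $C_0^+$ to $C_0^-$.

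A separating set $N$ must contain a node on each of these subcurves. As $|N|\leq4d$, it contains exactly one on each, and no others. Hence $\Gamma_N$ is a banana, and it becomes the rose when the two vertices are merged. By Proposition \ref{relation}, the function $\Lambda''$ agrees on $W$ with the function which Proposition \ref{formula} attaches to the pull-back of the single class $[B]$.

\medskip\noindent\textbf{Step 5: the leading coefficient.}
Let $U$ be the smooth stack of pairs $(\varphi,\pi)$ of covers of a smooth $P$, with the points $x_a$, $y^\pm$ and $p_i$, but without $F$. We require $\varphi$ to be unramified over the points $y$ and to have indices at most $2$ over the $x_a$. Contracting the rational trees gives a proper map from an open substack of $\cH$ onto $U$. Its generic degree is a positive constant, the number of labellings.

Over $U$, the curve $C\times_PE$ has one node for each ramification point of $\varphi$ above an $x_a$. The smoothing parameter of that node is the difference between the critical value and $x_a$. By Riemann's existence theorem, these differences are part of a coordinate system on $U$. So the preimage of the stratum $B$ is reduced of codimension $4d$. It is the substack $U_B$ where $\varphi=\pi\circ f$ with $f(p_i)=y_i^+$ for all $i$.

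By the projection formula, the terms of the pull-back of $[B]$ which lie over $U$ push forward to a positive multiple of $[U_B]$. The terms dominating a component of $U_B$ are those retained in Step 4, and the others push forward to zero. A point of $U_B$, together with a cover of $E$ of type $\tau^\flat$, is generically a cover of type $\tau^+$, up to labels and an ordering of the non-zero $2$-torsion points of $(E,x_1)$. We conclude that
\[\Phi(\tilde s^*\cR)=m\,\rho^+_*[\overline H_{\tau^+}]+(\text{a negligible class}),\qquad m>0.\]
By \eqref{zero}, this proves Theorem \ref{lower} in defect zero. \qed

\subsection{Case of positive defect}
We choose a marked type $\tau'$ with the same markings, genera and degrees and with smaller defect. We also choose a divisor class $\eta$ on $\overline H_{\tau'}$ which is pulled back from a tautological class on $X\times Y_{\tau'}$.

\medskip\noindent\textbf{First case:} some fiber contains at least two markings. Obtain $\tau'$ by dividing them into two non-empty sets, above points $y$ and $y'$. Let $\eta$ be the pull-back of the divisor $\{y=y'\}\subset\M_{1,\{y,y'\}}$.

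\medskip\noindent\textbf{Second case:} every fiber contains at most one marking, and a marking $p$ above $y$ has index $e+1\geq2$. Obtain $\tau'$ by lowering this index to $e$ and adding a free point for the same component. Let $\eta=e\psi_p-\psi_y$, with $\psi_p$ pulled back from $X$ and $\psi_y$ from $\M_{1,\{y\}}$. When all labels are kept, the corresponding difference of $\psi$ classes is zero. The comparison formula for forgetful maps therefore gives
\[\eta=t^*D_y-e\,s^*D_p.\]
Here $D_y$ is the sum of the boundary divisors with $y$ on a rational tail, and $D_p$ is the sum of those with $p$ the only marking on a rational tail.

\medskip
In both cases $\eta$ is a combination of boundary divisors, with coefficients depending only on the combinatorial type. By induction $\rho_*\eta$ is negligible. It remains so after projecting $Y_{\tau'}$ to its factor $Y_\tau$. We examine its terms using \eqref{gluing}.

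If the target has no component of genus one, or if the weight drops, the term is negligible by Lemmas \ref{rational} and \ref{normal}. In the remaining terms the target is $E_0\cup P$, with $E_0$ of genus one and $P$ rational. The components above $P$ are rational tails, each totally ramified over the node.

Suppose that some tail carries two markings. Their images and the free branch points of this tail give at least two distinct points of $P$ besides the node. If an unmarked tail has a free branch point, moving that point is then a non-trivial deformation which does not change the image under $\rho$, and the term is zero. Otherwise all unmarked tails have degree one. The cover of $E_0$ is then a marked type with fewer markings, where each marked tail is replaced by its node. It satisfies the hypothesis of the theorem. The tails give a tautological class by Lemma \ref{rational}, so the term is negligible by induction and (T1).

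Suppose that no tail carries two markings. Then $\rho$ factors through the moduli of the cover of $E_0$. The term is zero unless $P$ has no moduli, that is, unless it carries exactly two labelled points.

In the first case these points are $y$ and $y'$. The coefficient is positive and the cover of $E_0$ has type $\tau$.

In the second case the coefficient is zero unless $y\in P$. It is then a positive multiple of $1-e/e'$, where $e'$ is the index at the node of the tail containing $p$. By Riemann--Hurwitz, $e'=e$ unless the other point of $P$ is a free branch point of that tail. In that event $e'=e+1$, and the cover of $E_0$ has type $\tau$.

Thus, modulo negligible classes, $\rho_*\eta$ is a positive multiple of $\rho_*[\overline H_\tau]$. This completes the proof of Theorem \ref{lower}. \qed

\section{Finiteness of Hurwitz cycles}

\begin{proof}[Proof of Theorem \ref{precise}]
We show by induction on $w$ that $\El_w(X)$ lies in the span of the classes in the theorem. This is clear for $w=0$.

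Let $\xi_{\Gamma*}(H\times\alpha)$ be a generator with $H\neq0$ of weight $w$. If it is not of the required form, some vertex $v$ of $H$ satisfies $4d_v>3g_v-3+n_v$. In the type defining $H$, take as markings the retained points together with all ramification points. By (H3), every target point is the image of a marking, so this is a marked type without free points.

By Riemann--Hurwitz, the component $v$ has $n\leq n_v+2g_v-2$ markings. Hence
\[4d_v>3g_v-3+n_v\geq g_v-1+n.\]
Apply Theorem \ref{lower} and forget the additional markings. We find that $H$ lies in $\El_{w-1}$, and so the generator lies in $\El_{w-1}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Hurwitz cycles with $h=0$ lie in the finite-dimensional space $R^*(X)$. For $h\geq2$, the inequality $d_v(h-1)\leq g_v-1$ bounds $h$ and the degrees, so there are finitely many cycles up to scalars.

For $h=1$ we use Theorem \ref{precise}. There are finitely many graphs $\Gamma$ and subsets $V$. For each of them the degrees are bounded, so there are finitely many $H$ up to scalars, and $\alpha$ ranges over a finite-dimensional space.
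\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $S\subset\CH^{g-1}(\M_g)$ be the span of the classes $[Z(g,d)]$, and let $S_0$ be the kernel of its restriction to $M_g$. By Theorem \ref{main} and excision, $S_0$ has a finite basis represented by cycles $\Delta_1,\dots,\Delta_r$ supported on the boundary. Choose a complement $S_1$ of $S_0$ in $S$, and choose the $a_i(d)$ so that $[Z(g,d)]+\sum_ia_i(d)[\Delta_i]$ lies in $S_1$. Restriction to $M_g$ is injective on $S_1$ and sends this class to $[Z^o(g,d)]$.
\end{proof}

\end{document}
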